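\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\tc}{\tilde{\mathbf{c}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Shear wave tomography and mixed ray transforms]{Nonlinear shear wave tomography and invertibility of mixed ray transforms on simple manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness in the nonlinear problem that the mixed ray transform of $2+2$ tensors linearizes: the recovery of an anisotropic stiffness tensor from the polarization of shear waves obeying Rytov's law. With data on a band of frequencies, the gauge of the linear problem disappears. On a simple $3$-manifold all fifteen moduli acting on shear waves are determined, without smallness, under an explicit generic condition on one of the two media. For generic media, fourteen of them are determined along an arbitrarily thin bundle of rays, in any geometry. The result on simple manifolds rests on a linear theorem, which also shows that the transverse and mixed ray transforms of all orders are $s$-injective on every simple manifold of dimension $n\geq3$, and near any boundary point with one strictly convex direction.
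\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth compact connected Riemannian manifold with boundary, of dimension $n\geq3$. All tensor fields are smooth up to $\partial M$. We identify a symmetric $(k,\ell)$-tensor $f$ with a polynomial $f(x;v,\eta)$ of degree $\ell$ in $v\in T_xM$ and degree $k$ in $\eta\in T^*_xM$. Its mixed ray transform is
\[
L_{k,\ell}f(\gamma,\eta)=\int f(\gamma(t);\dot\gamma(t),\eta(t))\,\dd t,
\]
where $\gamma$ is a geodesic with endpoints on $\partial M$, and $\eta$ is parallel along $\gamma$ and conormal to $\dot\gamma$. The transverse ray transform is $T_k=L_{k,0}$. Multiples of $\langle v,\eta\rangle$ are invisible, so one works with the complementary space of trace-free tensors. Let $\mathcal B$ be the projection onto it, let $\dd'$ be the covariant derivative symmetrized in the lower indices, and put $\dd^{\mathcal B}=\mathcal B\dd'$. The transform is $s$-injective if its kernel consists of the fields $\dd^{\mathcal B}w$ with $w|_{\partial M}=0$. For $\ell=0$ this means injective, and we set $w=0$.

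Recall that $M$ is simple if it is non-trapping, has strictly convex boundary and has no conjugate points. Sharafutdinov \cite{Sh} proved $s$-injectivity under a smallness condition on the curvature. It is known on simple surfaces for $k,\ell\ge1$ \cite{dSZ}, and for $L_{1,1}$ and $L_{2,2}$ on generic simple $3$-manifolds \cite{dSUZ}. Uhlmann and Zhai \cite{UZ1,UZ2} used the method of \cite{UV} to treat $T_1$, $T_2$, $L_{1,1}$ and, for $n=3$, $L_{2,2}$. Their results hold near a strictly convex boundary point, and globally if $M$ carries a strictly convex function. A simple manifold need not carry such a function \cite{Am,Lam}.

For the linear problem we prove the following local and global results, for all $k\geq1$ and $\ell\geq0$.

\begin{theorem}\label{linloc}
Assume $\partial M$ is strictly convex at $x_0$ in one unit direction $v_0\in T_{x_0}\partial M$. Let $f$ be trace-free, with $L_{k,\ell}f=0$ on all short geodesics whose tangent vectors are close to $(x_0,v_0)$. Then $f=\dd^{\mathcal B}w$ near $x_0$, where $w$ is trace-free and vanishes on $\partial M$.
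\end{theorem}

\begin{theorem}\label{linglob}
Assume $(M,g)$ is simple. Then $T_k$ is injective and $L_{k,\ell}$ is $s$-injective.
\end{theorem}

Our main concern is the nonlinear problem behind $L_{2,2}$ \cite[Chapter 7]{Sh}. Let $n=3$ and let $g$ be the shear wave metric of an isotropic elastic medium. Let $\bc$ be an anisotropic perturbation of the stiffness, that is, a real tensor field with $\bc_{ijkl}=\bc_{jikl}=\bc_{klij}$. Define a symmetric endomorphism $A_\bc(v)$ of $v^\perp$ by $\langle A_\bc(v)e,e\rangle=\bc(e,v,e,v)$, and let $B_\bc(v)$ be its trace-free part. After a known positive factor is absorbed into $\bc$, the polarization $\eta\perp\dot\gamma$ of a wave with scaled frequency $\omega$ obeys Rytov's law
\begin{equation}\label{rytov}
\frac{D\eta}{\dd t}=-\mathrm i\omega A_\bc(\dot\gamma)\eta,\qquad |\dot\gamma|=1 .
\end{equation}
Let $S_\bc(\gamma,\omega)$ map the initial value of $\eta$ to its final value. Fix a set $\Lambda\subset\R$ with a finite accumulation point, for instance an interval. We say that $\bc$ and $\tc$ have the \textit{same polarization data} on $\gamma$ if, for every $\omega\in\Lambda$, the maps $S_\bc(\gamma,\omega)$ and $S_{\tc}(\gamma,\omega)$ differ by a scalar factor.

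Of the $21$ moduli in $\bc$, the map $A_\bc$ contains $15$, and $B_\bc$ contains all of these except the isotropic shear modulus. The linearization of $S_\bc$ at $\bc=0$ is a mixed ray transform $L_{2,2}$ and can have an infinite dimensional kernel. In Euclidean space, for example, $\bc=\nabla^4\phi$ is invisible to it for every $\phi\in C_c^\infty$. We show that generically the nonlinear problem has no such gauge.

For unit $v$ the eigenvalues of $B_\bc(x,v)$ are $\pm\sqrt{\Delta_\bc(x,v)}$, where $\Delta_\bc$ is a homogeneous polynomial of degree $8$ in $v$. Let $X$ be the covariant derivative along the geodesic flow. We call $\bc$
\begin{itemize}
\item \textit{nondegenerate} at $x$ if $\Delta_\bc(x,\cdot)$ has no repeated factor and no linear factor over $\C$;
\item \textit{twisted} at $x$ if the commutator $[B_\bc,XB_\bc](x,\cdot)$, a rational function of $v$, does not vanish identically on any complex plane $\xi\cdot v=0$.
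\end{itemize}

\begin{theorem}\label{nonloc}
Assume $n=3$. Let $\gamma_0$ be a geodesic which meets $\partial M$ exactly at its two endpoints, and transversally. Assume that $\bc$ is nondegenerate and twisted at each point of $\gamma_0$, and that $B_\bc(\dot\gamma_0)$ and $B_{\tc}(\dot\gamma_0)$ never vanish. If $\bc$ and $\tc$ have the same polarization data on all geodesics near $\gamma_0$, then $B_\bc(x,\cdot)=B_{\tc}(x,\cdot)$ for all $x$ near $\gamma_0$.
\end{theorem}

\begin{theorem}\label{nonglob}
Assume $n=3$ and $(M,g)$ is simple. Let $\bc$ be nondegenerate on a connected dense open subset of $M$ that meets $\partial M$, and let $\tc$ be arbitrary. If $\bc$ and $\tc$ have the same polarization data on all geodesics, then $B_\bc=B_{\tc}$. If $S_\bc=S_{\tc}$ for $\omega\in\Lambda$, then $A_\bc=A_{\tc}$, that is,
\[
\bc-\tc=q\otimes g+g\otimes q
\]
for a symmetric $2$-tensor $q$.
\end{theorem}

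Tensors of the last form do not enter \eqref{rytov}, so this conclusion is optimal. By Lemma \ref{generic}, the hypothesis of Theorem \ref{nonglob} holds for generic $\bc$, and also for every nowhere isotropic field with cubic symmetry. For generic $\bc,\tc$, almost every $\gamma_0$ is admissible in Theorem \ref{nonloc}. Hence $B_\bc$ is determined, among generic media, on every non-trapping manifold. We do not prove uniqueness from a single frequency, or for transversely isotropic $\bc$, for which $\Delta_\bc$ is a square. We prove no stability estimates.

The earlier results on \eqref{rytov} that we know concern its linearization \cite{Sh,SW,dSUZ,UZ2}. See \cite{LMOSZ} for a linearized problem with full wave data. For the electromagnetic analogue, where the unknown is a $2$-tensor, local uniqueness is proved in \cite{NS,Ho}. Seismologists have long used the frequency dependence of shear wave splitting to detect layered anisotropy \cite{SS}.

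Our main tool is the FBI transform with exponential weights \cite{Sj,Ma}, applied in the velocity variable only. The geodesic vector field is polynomial in that variable even when $g$ is merely smooth. This lets us deform geodesics as in the analytic support theorems \cite{BQ,Kr}. The multiplier in Lemma \ref{carleman} is modeled on the Pestov identity \cite{Sh}, and weights in the vertical frequency were used in negative curvature in \cite{PS}. Holomorphic dependence on the velocity is a basic tool on surfaces \cite{PSU,BP}.

Section \ref{transport} contains the local analysis of the transport equation. Theorems \ref{linloc} and \ref{linglob} are proved in Section \ref{mixed}, and Theorems \ref{nonloc} and \ref{nonglob} in Section \ref{shear}.

\section{The transport equation near a convex direction}\label{transport}

Let $\mathcal E$ be a complex vector bundle with an arbitrary connection, and let $X$ act on sections $u(x,v)\in\mathcal E_x$. A \textit{polynomial of degree $m$} is a section that is smooth in $x$ and a homogeneous polynomial of degree $m$ in $v$. It is zero if $m=-1$. In this section we work near an interior point $x_0$.

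\begin{proposition}\label{key}
Let $\gamma$ be the geodesic with initial data $(x_0,v_0)$, and let $\rho$ be smooth with
\[
\rho(x_0)=0,\quad \dd\rho(x_0)\neq0,\quad(\rho\circ\gamma)'(0)=0,\quad(\rho\circ\gamma)''(0)<0 .
\]
Let $u$ be smooth near $(x_0,v_0)$, positively homogeneous of degree $m-1$ in $v$, and zero for $\rho<0$. If $Xu=f$ is a polynomial of degree $m\geq0$, then $u$ is a polynomial near $(x_0,v_0)$.
\end{proposition}

Put $d=n-1$. Take coordinates $x=(t,y)\in\R\times\R^d$, trivialize $\mathcal E$, and restrict to $v=(1,p)$. By homogeneity the equation becomes
\begin{equation}\label{L}
Lu:=\big(\partial_t+p\cdot\partial_y+F(t,y,p)\cdot\partial_p+H(t,y,p)\big)u=f .
\end{equation}
Here $F=p\,\Gamma^t(v,v)-\Gamma^y(v,v)$ is real, $H$ is a matrix, and both are polynomials in $p$ of degree at most $3$.

\subsection{A Carleman estimate}
For $0<h\le1$ and $\zeta=a-\mathrm ib\in\C^d$ put
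\[
Tu(t,y,\zeta)=h^{-3d/4}\int e^{-(\zeta-p)^2/2h}u(t,y,p)\,\dd p .
\]
Then $TL=\tilde LT$, where $\tilde L$ is obtained from $L$ by replacing $\partial_p$ with $\partial_\zeta$ and $p$ with $\zeta+h\partial_\zeta$. For complex $p$,
\begin{equation}\label{kernel}
e^{-|b|^2/2h}\big|e^{-(\zeta-p)^2/2h}\big|=\exp\Big(\frac{-|a-\Re p|^2+2b\cdot\Im p+|\Im p|^2}{2h}\Big).
\end{equation}
For a set $S$ of points $(t,y,a,b)$ write
\[
|V|_S=\|e^{-|b|^2/2h}V\|_{L^2(S)},\qquad\|V\|_S=|V|_S+|h\partial_yV|_S .
\]

\begin{lemma}\label{carleman}
Let $Q,Q'$ be compact with $Q\subset\operatorname{int}Q'$, and let
\[
G=c_1|b-b_0|^2+c_2(t-t_0)^2+\psi(y-ta,a),
\]
where $c_1,c_2>0$ and $\psi$ is smooth and real. There are $\delta,\varepsilon_0,C>0$ with the following property. If the coefficients of $F$ and $H$ have $C^1$ norm at most $\varepsilon_0$ on $Q'$, then
\begin{equation}\label{carl}
\begin{split}
\|V\|_{Q\cap\{G\geq0\}}\leq{}&C\big(\|V\|_{(Q'\setminus Q)\cap\{G\geq-1\}}+|\tilde LV|_{Q'\cap\{G\geq-1\}}\big)\\
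&+Ce^{-\delta/h}\big(\|V\|_{Q'}+|\tilde LV|_{Q'}\big)
\end{split}
\end{equation}
for all $h\le 1$ and all smooth $V$ that are holomorphic in $\zeta$.
\end{lemma}

\begin{proof}
\textit{Step 1. Conjugation.} Fix a smooth nondecreasing $\theta$, equal to $-1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Set
\[
\Phi=\delta\theta(G),\quad\kappa=\delta\theta'(G)\geq0,\quad\varphi=|b|^2/2-\Phi,\quad W=e^{-\varphi/h}V,
\]
and $P=he^{-\varphi/h}\tilde Le^{\varphi/h}$, $D=-\mathrm ih\partial_y$. Note that $\partial_{\bar\zeta}=\frac12(\partial_a-\mathrm i\partial_b)$. The operators $Z_j=h\partial_{\bar\zeta_j}+\varphi_{\bar\zeta_j}$ commute and annihilate $W$. Conjugation turns $h\partial_\zeta$ into $q-Z^*$ and $\zeta+h\partial_\zeta$ into $\pi-Z^*$, where
\[
q=2\varphi_\zeta=\mathrm ib-\kappa(G_a+\mathrm iG_b),\qquad\pi=a-\kappa(G_a+\mathrm iG_b).
\]
Move all factors $Z_j^*$ to the left. Each commutator with a function produces a factor $h$, so
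\begin{equation}\label{P}
P=P_0-\sum_jZ_j^*(\mathrm iD_j-\Phi_{y_j})+he_0+\sum_{1\leq|\nu|\leq4}(Z^*)^\nu e_\nu,
\end{equation}
where the $e_\nu$ are matrix functions of size $O(\varepsilon_0)$ and
\[
P_0=h\partial_t-\Phi_t+\pi\cdot(h\partial_y-\Phi_y)+F(t,y,\pi)\cdot q .
\]
Expanding in $\kappa$ gives $F(t,y,\pi)\cdot q=\mathrm iF(t,y,a)\cdot b+\kappa R$ with $R=O(\varepsilon_0)$. Put $\alpha=\Re\pi$. Since $F$ is real,
\begin{equation}\label{P0}
P_0=hY+\mathrm iw+\kappa\mathcal M,
\end{equation}
where $Y=\partial_t+\alpha\cdot\partial_y$, the function $w=\kappa^2G_b\cdot G_y+F(t,y,a)\cdot b+\kappa\Im R$ is real, and
\[
\mathcal M=G_b\cdot D-G_t-\alpha\cdot G_y+\Re R .
\]
Let $\epsilon=\delta+\varepsilon_0$. Then $w=O(\epsilon)$, $\alpha=a+O(\epsilon)$ and
\[
\mathcal M=2c_1(b-b_0)\cdot D-2c_2(t-t_0)+O(\epsilon).
\]
These remainders are real functions. Their bounds persist after one derivative in $(t,y)$, or any fixed number in $(a,b)$. The operator $\mathcal M$ is symmetric.

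\textit{Step 2. The multiplier.} Take a real $\chi\in C_c^\infty(\operatorname{int}Q')$ equal to $1$ near $Q$. Put $W_1=\chi W$ and, with unweighted $L^2$ norms,
\[
I^2=\|W_1\|^2+\|DW_1\|^2,\qquad J^2=\int_{Q'\setminus Q}\big(|W|^2+|DW|^2\big).
\]
We compute $h^{-1}\Re\langle PW,\chi\mathcal M\chi W\rangle$. Every derivative falling on $\chi$ comes with a factor $h$, so such terms contribute $O(J^2)$. The three terms of \eqref{P0} give
\begin{align*}
\Re\langle YW_1,\mathcal MW_1\rangle&=-\tfrac12\Re\langle[Y,\mathcal M]W_1,W_1\rangle+O(\epsilon I^2)=c_2\|W_1\|^2+O(\epsilon I^2),\\
h^{-1}\Re\langle\mathrm iwW_1,\mathcal MW_1\rangle&=\tfrac12\langle(G_b\cdot w_y)W_1,W_1\rangle=O(\epsilon I^2),\\
h^{-1}\langle\kappa\mathcal MW_1,\mathcal MW_1\rangle&\geq0 .
\end{align*}
In the remaining terms of \eqref{P} we move $(Z^*)^\nu$ to the other side. As $ZW=0$, only the iterated commutator $(\operatorname{ad}Z)^\nu(\chi\mathcal M\chi)$ survives. It is $h^{|\nu|}$ times a first order operator in $D$ with bounded coefficients. So the terms containing the $e_\nu$ contribute $O(\epsilon I^2+J^2)$. Finally,
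\[
[Z_j,\mathcal M]=h\big(-\mathrm ic_1D_j+O(\epsilon)\big),
\]
so the first sum in \eqref{P} contributes $c_1\|DW_1\|^2+O(\epsilon I^2+J^2)$. For small $\epsilon$ we obtain
\[
I\leq C\big(h^{-1}\|\chi PW\|+J\big).
\]
Now $|W|+|DW|$ is comparable to $e^{-\varphi/h}(|V|+|h\partial_yV|)$. Also $\Phi\leq0$, with $\Phi=0$ on $\{G\geq0\}$ and $\Phi=-\delta$ on $\{G\leq-1\}$. This gives \eqref{carl}.
\end{proof}

Below we write $\varrho=|(y-ta,a)|$.

\subsection{Analyticity in the velocity}

\begin{lemma}\label{analytic}
In the setting of Proposition \ref{key}, $u$ extends holomorphically in $v$ to a complex neighborhood of $v_0$, smoothly in $x$ near $x_0$.
\end{lemma}

\begin{proof}
\textit{Step 1. Rescaling.} Choose coordinates in which $\gamma$ is the $t$-axis. Then $F(t,0,0)=0$ and $\rho\leq-ct^2+C|y|$. Replace $(t,y,p)$ by $(\varepsilon t,\varepsilon^3y,\varepsilon^2p)$ with $\varepsilon$ small. Now \eqref{L} holds for $|t|\leq2$ and $|y|,|p|\leq10$. The coefficients of $F,H$ are $O(\varepsilon)$ in $C^2$, and $u=0$ for $|t|\geq1$. Multiply $u$ by a cutoff in $(y,p)$ equal to $1$ for $|y|,|p|\leq6$.

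Let $(y_z(t),p_z(t))$ be the characteristic of $L$ with value $z\in\R^{2d}$ at $t=0$. For $0<r\leq1/40$ and $|z|\leq1-40r$ set
\[
u_{z,r}(t,y,p)=u\big(t,y_z(t)+ry,p_z(t)+rp\big).
\]
These functions are bounded in every $C^N$, uniformly in $z,r$. For $|y|\leq54$ and $|p|\leq20$ they solve equations of the form \eqref{L}, with $F$ replaced by
\[
r^{-1}\big(F(t,y_z+ry,p_z+rp)-F(t,y_z,p_z)\big).
\]
The new $F,H$ have coefficients that are $O(\varepsilon)$ in $C^1$, and the new sources are polynomials in $p$ with bounded coefficients, uniformly in $z,r$. Define
\[
S=\{|t|\leq1,\ \varrho\leq1,\ 2\leq|b|\leq8\},\qquad\mathcal N(r,h)=\sup_{|z|\leq1-40r}\|Tu_{z,r}\|_S .
\]
Integration by parts in $p$ gives $\mathcal N(r,h)\leq C_Nh^N$ for all $N$, uniformly in $r$.

\textit{Step 2. A recursion.} We claim that, with $C,c>0$ independent of $r$ and $h$,
\begin{equation}\label{rec}
\mathcal N(r,h)\leq C\mathcal N(r/2,h/2)+Ce^{-c/h}.
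\end{equation}
Apply Lemma \ref{carleman} to $V=Tu_{z,r}$, with $G=|b|^2+t^2-3-\varrho^2$ and
\[
Q=\{|t|\leq1,|b|\leq16,\varrho\leq17\},\qquad Q'=\{|t|\leq2,|b|\leq17,\varrho\leq18\}.
\]
We have $S\subset Q\cap\{G\geq0\}$, and only $|t|\leq1$ matters. There $G\geq-1$ implies $|b|\geq1$ and $\varrho<|b|$. The transform of a polynomial is $h^{-d/4}$ times a polynomial in $\zeta$ with bounded coefficients. By \eqref{kernel}, the region $|p|\geq20$ contributes $O(e^{-c/h})$. Hence $|\tilde LV|_{Q'\cap\{G\geq-1\}}=O(e^{-c/h})$. The norms over $Q'$ grow at most polynomially in $1/h$. Therefore
\[
\|V\|_S\leq C\|V\|_{S'}+Ce^{-c/h},\qquad S'=\{|t|\leq1,\ \varrho\leq17,\ 16\leq|b|\leq17\}.
\]

Cover $S'$ by a fixed finite number of pieces $\{|(y-ta,a)-e|\leq1/4\}$ with $e=(e_y,e_p)$, $|e|\leq17$. For one piece put $z'=z+re$, so that $|z'|\leq1-20r$. Then
\[
u_{z,r}(t,y,p)=u_{z',r/2}\big(t,2(y-y_*(t)),2(p-p_*(t))\big),
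\]
where $(y_*,p_*)=(e_y+te_p,e_p)+O(\varepsilon)$. For the transform of $u_{z',r/2}$ with parameter $h/2$, the point with the same position and frequency as $(t,y,a,b)$ is
\[
\big(t,\,2(y-y_*),\,2(a-p_*),\,b/4\big).
\]
It satisfies $\varrho\leq\frac12+O(\varepsilon)$ and $4\leq|b|\leq\frac{17}4$. So a neighborhood of fixed size in the last two variables lies in $S$.

For fixed $(t,y)$, both weighted transforms are $h^{-d/2}$ times the coefficients of one function against $L^2$-normalized Gaussian wave packets, up to constant and unimodular factors. The widths are $h^{1/2}$ and $(h/8)^{1/2}$. Two such packets with positions $a,a'$ and frequencies $b/h,b'/h$ have inner product $O(e^{-c(|a-a'|^2+|b-b'|^2)/h})$. Discard $|p|\geq30$, at an exponentially small cost, and expand in the second family. Schur's test then bounds the norm of $V$ on our piece by $C\mathcal N(r/2,h/2)+Ce^{-c/h}$, with no loss of powers of $h$. The same applies to $h\partial_yV$. This proves \eqref{rec}.

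\textit{Step 3. Conclusion.} By Step 1, $C^j\mathcal N(2^{-j}r,2^{-j}h)\to0$ as $j\to\infty$. Iterating \eqref{rec} therefore gives
\[
\mathcal N(r,h)\leq\sum_{j\geq0}C^{j+1}e^{-c2^j/h}\leq C'e^{-c/h}.
\]
Rename $u_{0,1/40}$ as $u$. Each derivative of $e^{-|b|^2/2h}Tu$ is bounded by a power of $1/h$. By interpolation, each is $O(e^{-c/2h})$ on compact subsets of $\operatorname{int}S$. We use the standard formula
\[
u(p)=(2\pi)^{-d}\iint e^{\mathrm i(p-p')\cdot\xi-|\xi|(p-p')^2/8}\Big(1+\frac{\mathrm i(p-p')\cdot\xi}{8|\xi|}\Big)u(p')\,\dd p'\dd\xi,
\]
obtained from Fourier inversion by the deformation $\xi\mapsto\xi+\mathrm i|\xi|(p-p')/8$. Write $\xi=b/h$ with $|b|=4$. The inner integral is $h^{3d/4}e^{-8/h}$ times a bounded linear combination of $Tu$ and $h\partial_\zeta Tu$ at $\zeta=p-\mathrm ib$. For $(t,y)$ near $0$ and $p$ in a fixed complex neighborhood of $0$, it thus decays exponentially in $|\xi|$, and so do all its derivatives in $(t,y)$. The formula defines the required extension.
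\end{proof}

\subsection{Proof of Proposition \ref{key}}
By Lemma \ref{analytic} and homogeneity, $u$ extends to a complex cone around $v_0$. The extension solves $Xu=f$ and vanishes for $\rho<0$. Choose new coordinates with $t=\rho$ and $v_0=\partial_{y_1}$. Write $v=(v^0,v^1,v')$ and $p=(p_1,p')$, so that $v_0$ corresponds to $p_1=\infty$. On a cone $|(v^0,v')|<c|v^1|$,
\begin{equation}\label{laurent}
u=\sum_{j\geq0}(v^1)^{m-1-j}u_j(x;v^0,v'),
\end{equation}
with $u_j$ a homogeneous polynomial of degree $j$. We must show that $u_j=0$ for $j\geq m$, in one neighborhood of $x_0$.

\textit{Step 1. The weight.} Let $e_1$ be the first basis vector of $\R^d$ and
\[
G=8|b-e_1|^2+4(t-1)^2-11-4\varrho^2,\qquad Q=\{|t|,|b|,\varrho\leq1\}.
\]
Since $G(0)=1$, the set $Q\cap\{G\geq0\}$ contains a ball of some radius $\sigma_0$ about the origin. On $\partial Q\cap\{t\geq0,\ b\in[0,\infty)e_1\}$ we have $G\leq-3$. By compactness there are $Q'\subset\{|t|,|b|,\varrho\leq2\}$, slightly larger than $Q$, and $\sigma\in(0,1)$ such that
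\begin{equation}\label{K}
b_1\leq-\sigma\ \text{ or }\ |b'|\geq\sigma\qquad\text{on }K=(Q'\setminus Q)\cap\{G\geq-1,\ t\geq0\}.
\end{equation}
Take $\delta,\varepsilon_0$ from Lemma \ref{carleman}, and fix $\beta=\min(\delta,\sigma^2,\sigma_0)/20$.

\textit{Step 2. The contours.} After a dilation of $y_1$, the cone in \eqref{laurent} contains all $(1,p)$ with $|p_1|>\beta/2$ and $|p'|<10$. After a further dilation of all of $x$, the function $u$ is defined for $|t|\leq2$, $|y|\leq30$, and the coefficients of $F,H$ are as small as we like.

For $|t|\le2$, $|y|\leq6$ and real $p$ with $|p_1|\leq1$, $|p'|\leq6$, let $u^\flat$ be the smooth solution of $Lu^\flat=f$ that vanishes for $t<0$. It is obtained by integration along the real characteristics, on which $p$ changes by less than $\beta/8$. Hence $u^\flat=u$ for $|p_1|>3\beta/4$.

Let $\mathcal C_\pm$ be the positively oriented boundary of $\{|p_1|<\beta,\ \pm\Im p_1>0\}$. On $\mathcal C_\pm$ let $\tilde u$ be $u^\flat$ on the diameter and $u$ on the arc. Near the corners $\tilde u$ is the restriction of one holomorphic function, so integration by parts along $\mathcal C_\pm$ never produces boundary terms. Take $\chi\in C_c^\infty(\{|p'|<5\})$ equal to $1$ for $|p'|\leq4$, and set
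\[
V_\pm=h^{-3d/4}\int_{\R^{d-1}}\int_{\mathcal C_\pm}e^{-(\zeta-p)^2/2h}\chi(p')\tilde u\,\dd p_1\dd p' .
\]

\textit{Step 3. Estimates for $V_+$.} By \eqref{kernel}, $\|V_+\|_{Q'}=O(e^{3\beta/h})$. By Cauchy's theorem $f$ does not contribute to $\tilde LV_+$. Only the term containing $\partial_{p'}\chi$ remains, and it is supported in $|p'|\geq4$. So $|\tilde LV_+|_{Q'}=O(e^{-1/h})$. We claim that $\|V_+\|_K=O(h^\infty)$, and use \eqref{K}.

\textit{Case 1: $b_1\leq-\sigma$.} On $\mathcal C_+$ the expression \eqref{kernel} is at most $1$, and $|\zeta_1-p_1|\geq\sigma/2$. Repeated integration by parts in $p_1$ gives the claim.

\textit{Case 2: $|b'|\geq\sigma$.} The diameter contributes $O(h^\infty)$, by integration by parts in $p'$. On the arc $u$ is holomorphic in $p'$. We deform $p'$ to $p'-\mathrm i\chi_1(p')b'$, where $0\leq\chi_1\leq1$ is supported in $|p'|<4$ and equals $1$ for $|p'|\leq3$. Where $\chi_1\ne1$ we have $|a'-\Re p'|\geq1$. So \eqref{kernel} is at most $e^{(3\beta-\sigma^2/2)/h}$ on the new contour, and the claim follows.

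Since $V_+=0$ for $t<0$, Lemma \ref{carleman} gives $\|V_+\|=O(h^\infty)$ on the ball of radius $\sigma_0$. The same holds for $V_-$, by the reflection $(y_1,p_1)\mapsto(-y_1,-p_1)$.

\textit{Step 4. The moments.} In $V=V_++V_-$ the diameters cancel, leaving the circle $|p_1|=\beta$. By the mean value inequality on balls of radius $h$ in $\zeta$, we have $V(\cdot,a)=O(h^\infty)$ in $L^2(\{|(t,y)|<\sigma_0/2\})$, uniformly for real $|a|\leq\sigma_0/2$. Let $\psi\in C_c^\infty(\{|a'|<\sigma_0/4\})$ and $j\geq0$. Then
\[
h^{d/4}\int_{\R^d}a_1^j\psi(a')V(t,y,a)\,\dd a\longrightarrow0\qquad(h\to0),
\]
because the region $|a_1|\geq\sigma_0/4$ is exponentially small by \eqref{kernel}. The limit is also $(2\pi)^{d/2}\int\oint p_1^j\psi(p')u\,\dd p_1\dd p'$. Thus $u_j(x;1,p')=0$ for $j\geq m$, $|x|<\sigma_0/2$ and all small real $p'$. So these $u_j$ vanish. \qed

\section{Mixed ray transform of $k+\ell$ tensors}\label{mixed}

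\subsection{Tensors with values in a bundle}
Let $f$ be an $\mathcal E$-valued polynomial of degree $m\geq0$. Let $If(\gamma)$ be the integral of $f(\gamma,\dot\gamma)$, computed in a parallel frame. Let $u$ solve $Xu=f$ and vanish at the initial point of each geodesic.

\begin{proposition}\label{poly}
\textup{(a)} If $If=0$ on the geodesics in Theorem \ref{linloc}, then near $(x_0,v_0)$ the solution $u$ is a polynomial of degree $m-1$ vanishing on $\partial M$.

\textup{(b)} If $M$ is simple and $If=0$, the same holds on all of $TM\setminus0$.
\end{proposition}

\begin{proof}
\textit{Step 1. The boundary jet.} This step is standard, cf.\ \cite{LSU}. Let $\rho$ define $\partial M$, with $\rho>0$ inside, and suppose $f=\rho^jf_j$. Let $v\in T_x\partial M$ be a strictly convex direction, close to $v_0$ in case (a). On short geodesics that tend to $(x,v)$ and have $\max\rho=s$,
\[
If=c\,s^{j+1/2}\big(f_j(x,v)+o(1)\big),\qquad c>0 .
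\]
So $f_j(x,\cdot)$ vanishes on an open subset of $T_x\partial M$. Hence $f_j=\dd\rho(v)w_j$ on $\partial M$ for a polynomial $w_j$, and $f-X(\rho^{j+1}w_j)/(j+1)=O(\rho^{j+1})$. By induction and Borel's lemma, we can subtract from $u$ a polynomial vanishing on $\partial M$ so that $f$ becomes flat at $\partial M$ (near $x_0$ in case (a)). Extend $f$ by zero to a larger manifold. Then $u$ extends smoothly, and it vanishes outside $M$ because $If=0$. Proposition \ref{key} proves (a).

\textit{Step 2. A first bad geodesic.} For (b), take the larger manifold $M_1$ to be simple. Its nontangential maximal oriented geodesics form a connected manifold $\mathcal G$ of dimension $2n-2$. Call a geodesic \textit{good} if $u$ is a polynomial near each of its tangent vectors. The good geodesics form an open set, which contains those missing $M$. If all are good, then $\partial_v^mu=0$ and we are done.

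Otherwise there is a coordinate ball of good geodesics with a bad geodesic $\gamma$ on its boundary. So there is a function $\phi$ near $\gamma$ in $\mathcal G$, with $\phi(\gamma)=0$ and $\dd\phi(\gamma)\neq0$, such that $\{\phi<0\}$ is good. We regard $\phi$ as a function on $SM_1$ with $X\phi=0$. Call $t$ \textit{critical} if $\partial_v\phi=0$ at $(\gamma(t),\dot\gamma(t))$. As there are no conjugate points, the spheres of directions at two different points of $\gamma$ have complementary tangent spaces in $T_\gamma\mathcal G$. Hence at most one $t$ is critical.

Let $\mathcal I$ be the open set of $t$ such that $u$ is a polynomial near $(\gamma(t),\dot\gamma(t))$. It contains both ends of $\gamma$. Suppose $t_1\in\overline{\mathcal I}$ is not critical. Near $(\gamma(t_1),\dot\gamma(t_1))$ we use $\phi$ as a fiber coordinate, so that the sets $\{\phi(x,\cdot)<0\}$ are nonempty and connected. On each of them $u(x,\cdot)$ agrees with one polynomial $w(x,\cdot)$. This polynomial is smooth in $x$, and $Xw=f$. For $t\in\mathcal I$ close to $t_1$, the difference $u-w$ is a polynomial near $(\gamma(t),\dot\gamma(t))$. It vanishes on an open subset of each nearby fiber, so it vanishes there. Since $X(u-w)=0$, we get $t_1\in\mathcal I$. Thus $\mathcal I$ contains every noncritical $t$.

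\textit{Step 3. The critical point.} Let $t=0$ be critical, and put $(x_0,v_0)=(\gamma(0),\dot\gamma(0))$. Add to $\phi$ a large multiple of the squared distance to $\gamma$ in $\mathcal G$, so that $\partial_v^2\phi>0$ at $(x_0,v_0)$. For $x$ near $x_0$, the function $\phi(x,\cdot)$ is then strictly convex on a fixed coordinate ball, with a smooth minimum point $v_*(x)$. Put $\rho_*(x)=\phi(x,v_*(x))$.

Take coordinates $(t,y,p)$ in which $\gamma$ is the $t$-axis. Then $\phi(t,0,0)=0$, and at the origin $\phi_p=0$, so $\phi_y\neq0$. Differentiating $X\phi=0$ in $p$ gives $\phi_{tp}=-\phi_y$ there. Hence $\dd\rho_*(x_0)\neq0$ and
\[
\rho_*(\gamma(t))=-\tfrac12t^2\,\phi_{pp}^{-1}\phi_y\cdot\phi_y+O(t^3).
\]
Let $w$ be the polynomial of degree $m-1$ with $\partial_v^{m-1}w=\partial_v^{m-1}u(x,v_*(x))$, or $w=0$ if $m=0$. If $\rho_*(x)<0$, the set $\{\phi(x,\cdot)<0\}$ is connected and contains $v_*(x)$, so $u=w$ on it. Therefore $X(u-w)=f-Xw$ vanishes for $\rho_*<0$ and all $v$.

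As in Step 2, $u-w$ vanishes near $(\gamma(\pm t_1),\dot\gamma(\pm t_1))$ for small $t_1>0$. The function $\rho_*$ is concave along geodesics near $\gamma|_{[-t_1,t_1]}$. So every $(x,v)$ near $(x_0,v_0)$ with $\rho_*(x)<0$ flows, forward or backward within $\{\rho_*<0\}$, into one of these two neighborhoods. Thus $u-w=0$ at $(x,v)$. Proposition \ref{key} applied to $u-w$ gives $0\in\mathcal I$. So $\gamma$ is good, a contradiction.
\end{proof}

\subsection{The gauge and the proof of Theorems \ref{linloc} and \ref{linglob}}
For a $2$-form $\sigma$ put $\hat f(x,v)(\sigma)=f(x;v,\iota_v\sigma)$. This is a polynomial of degree $k+\ell$ with values in $S^k(\Lambda^2TM)$. If $\sigma$ is parallel along $\gamma$, then $\iota_{\dot\gamma}\sigma$ is parallel and conormal to $\dot\gamma$. So $I\hat f=0$. By Proposition \ref{poly}, the solution of $Xu=\hat f$ is a polynomial vanishing on $\partial M$. By its definition as an integral, $u(x,v)(\sigma)$ depends on $\sigma$ only through $\iota_v\sigma$, for $v$ in an open set.

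Fix $x$, and put $P_i(v,\eta)=u(x,v)(\dd x^i\wedge\eta)$. If $\langle v,\eta\rangle=0$, then $\iota_v(\dd x^i\wedge\eta)=v^i\eta$. Hence
\[
(v^2)^kP_1=(v^1)^kP_2\qquad\text{in the domain }\mathcal A=\C[v,\eta]/(\langle v,\eta\rangle).
\]
For $n\geq3$ the form $\sum_{i\geq2}v^i\eta_i$ is irreducible. So $v^1$ is prime in $\mathcal A$, and it does not divide $v^2$. It follows that $P_1=(v^1)^kw$ in $\mathcal A$, where $w$ has degree $\ell-1$ in $v$ and $k$ in $\eta$. In particular $w=0$ if $\ell=0$. Taking the trace-free representative, we have $u=\hat w$.

The bundle map $w\mapsto\hat w$ is injective on trace-free tensors. So $w$ is smooth and vanishes on $\partial M$. Finally $\hat f=X\hat w=\widehat{\dd^{\mathcal B}w}$, which gives $f=\dd^{\mathcal B}w$. \qed

\section{The nonlinear problem for shear waves}\label{shear}

Now $n=3$. In an orthonormal frame at $x$, let $\mathcal R=\C[v][|v|^{-2}]$, where $|v|^2=\sum v_i^2$. Since $|v|^2$ is irreducible, every nonzero linear form $\xi=\xi\cdot v$ is prime in $\mathcal R$. We extend endomorphisms of $v^\perp$ by zero on $v$. With $\Pi=\mathrm{Id}-|v|^{-2}v\otimes v$ and $C_{ik}=\bc_{ijkl}v^jv^l$,
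\[
A_\bc=\Pi C\Pi,\qquad B_\bc=A_\bc-\tfrac12(\operatorname{tr}A_\bc)\Pi,\qquad B_\bc^2=D_\bc\Pi,\qquad\Delta_\bc=|v|^4D_\bc .
\]
Here $D_\bc=\frac12\operatorname{tr}(\Pi C\Pi C)-\frac14(\operatorname{tr}\Pi C)^2$. So $|v|^4B_\bc$ and $\Delta_\bc$ are polynomials of degrees $6$ and $8$. These formulas also make sense for complex $\bc$. Let $\mathfrak B$ be the vector bundle over $M$ whose fiber consists of the functions $B_\bc(x,\cdot)$. We abbreviate $B=B_\bc$, $\tilde B=B_{\tc}$, and so on.

If $B_\bc=0$, then $\bc(e,v,e,v)$ depends only on $v$ for orthonormal $e,v$. It is symmetric in $e$ and $v$, and any two vectors have a common perpendicular, so it is constant. If $A_\bc=0$, then $\bc$, as a quadratic form on symmetric matrices, vanishes on all trace-free matrices with determinant zero. In any orthonormal basis these fill three lines in the plane of diagonal trace-free matrices. So $\bc$ vanishes on all trace-free matrices, and $\bc=q\otimes g+g\otimes q$.

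We have $S_\bc=\exp(-\frac{\mathrm i\omega}2\int_\gamma\operatorname{tr}A_\bc)\,S^0_\bc$, where $S^0_\bc$ is defined with $B$ in place of $A_\bc$. In parallel frames $\det S^0_\bc=1$. So equal polarization data give $S^0_\bc=\pm S^0_{\tc}$ for $\omega\in\Lambda$. Both sides are entire in $\omega$, and $S^0_\bc=S^0_{\tc}=\mathrm{Id}$ at $\omega=0$. Hence
\begin{equation}\label{S0}
S^0_\bc(\gamma,\omega)=S^0_{\tc}(\gamma,\omega)\qquad\text{for all }\omega\in\C .
\end{equation}

\subsection{Complex ellipticity}
We will derive from \eqref{S0} differential equations whose symbols are injective at all nonzero complex covectors. The algebraic reason is the following.

\begin{lemma}\label{commutant}
Let $\bc$ be nondegenerate at $x$, and let $E\in\mathfrak B_x\otimes\C$.

\textup{(a)} If $[B,E]=0$, then $E\in\C B$.

\textup{(b)} If a nonzero linear form $\xi$ divides $E$ and $\xi^{13}$ divides $[B,E]$, then $E=0$.
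\end{lemma}

\begin{proof}
Commuting trace-free endomorphisms of a plane are proportional. So in (a), $E=\kappa B$ with $\kappa$ rational and homogeneous of degree $0$. Then $\kappa^2\Delta=\frac12|v|^4\operatorname{tr}E^2$ is a polynomial. As $\Delta$ has no repeated factor, $\kappa$ is a polynomial, hence a constant.

In (b), the polynomial $|v|^8[B,E]$ has degree $12$, so it vanishes and $E=\kappa B$. Then $\xi$ divides $\kappa^2\Delta$, which forces $\kappa=0$.
\end{proof}

The next lemma is a classical property of systems of finite type, cf.\ \cite{Sp}.

\begin{lemma}\label{finite}
Let smooth functions $U_j$ solve a finite system $\sum_jP_{ij}U_j=0$, where $P_{ij}$ is a linear differential operator of order at most $s_j-r_i$ with smooth coefficients. Assume that at $x_0\in M$ the matrix of symbols of orders $s_j-r_i$ is injective for all $\xi\in\C^n\setminus0$. If all $U_j$ are flat at $x_0$, then they vanish near $x_0$.
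\end{lemma}

\begin{proof}
The maximal minors of the symbol have no common zero other than $0$. By the Nullstellensatz and Cramer's rule, for large $N$ each row vector $\xi^\nu e_j$ with $|\nu|=N+s_j$ is a combination of the rows of the symbol. The coefficient of the $i$th row can be taken homogeneous of degree $N+r_i$.

Differentiate the $i$th equation $N+r_i$ times in all possible ways. In the resulting system, the matrix acting on the derivatives of $U_j$ of order $N+s_j$ is injective at $x_0$, hence near $x_0$. So these derivatives are smooth linear combinations of lower ones. The vector of lower derivatives then solves a homogeneous linear ODE along each segment from $x_0$, and it vanishes at $x_0$.
\end{proof}

\subsection{Proof of Theorem \ref{nonglob}}
\textit{Step 1. A polynomial hierarchy.} Along each geodesic let $Y,\tilde Y$ be the fundamental solutions of \eqref{rytov} with $B,\tilde B$ in place of $A_\bc$. Expand $Y\tilde Y^{-1}=\Pi+\sum_{j\geq1}(\mathrm i\omega)^jU_j$, and extend $U_j$ to be positively homogeneous of degree $j$ in $v$. Put $E=\tilde B-B$ and $\mathcal TW=W\tilde B-BW$. Then
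\begin{equation}\label{hier}
XU_1=E,\qquad XU_{j+1}=\mathcal TU_j\quad(j\geq1).
\end{equation}
By \eqref{S0}, each $U_j$ vanishes at both ends of every geodesic. Apply Proposition \ref{poly}(b) with $\mathcal E=\operatorname{End}(TM)\otimes\C$. Since $X|v|^2=0$, induction shows that $|v|^{4j}U_j$ is a polynomial of degree $5j$ vanishing on $\partial M$. So the first fourteen equations in \eqref{hier} form a linear system on $M$ for the finitely many coefficients of $E,U_1,\dots,U_{14}$. Give these unknowns the weights $s=0,1,\dots,14$, and the equations the weights $r=0,\dots,13$.

\textit{Step 2. The symbol.} Consider a nondegenerate point where $\tilde B=B$. An element $(E_*,W_1,\dots,W_{14})$ of the kernel of the symbol at $\xi\neq0$ satisfies
\begin{equation}\label{symb}
\xi W_1=E_*,\qquad\xi W_{j+1}=\mathcal TW_j .
\end{equation}
Here $\mathcal T=-\operatorname{ad}B$, and $\mathcal T^3=4D\mathcal T$ on endomorphisms of $v^\perp$. Therefore
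\[
\xi^{14}W_{14}=\mathcal T^{13}E_*=-(4D)^6[B,E_*].
\]
As $\xi$ does not divide $D$, Lemma \ref{commutant}(b) gives $E_*=0$, and then all $W_j=0$. So the symbol is injective.

\textit{Step 3. The boundary.} Let $\Omega$ be the set in the theorem. Work near a point of $\Omega\cap\partial M$, with boundary defining function $\rho$ and $\xi=\dd\rho$. If a polynomial $U$ vanishes on $\partial M$ and $XU=O(\rho^s)$, then $U=O(\rho^{s+1})$, because $X(\rho^iW)=i\rho^{i-1}\xi W+O(\rho^i)$. Suppose $E=\rho^rE_*$ with $r\geq0$. Then $U_j=\frac{r!}{(r+j)!}\rho^{r+j}W_j$, and \eqref{symb} holds on $\partial M$. If $r\geq1$, Step 2 gives $E_*=0$ on $\partial M$.

If $r=0$, then on $\partial M$ the form $\xi$ divides $E=\mathcal T\Pi$, and $\xi^{13}$ divides $\mathcal T^{13}\Pi$. By the binomial theorem, $\mathcal T^{13}\Pi=\alpha\tilde B-\alpha'B$ with $\alpha,\alpha'\in\mathcal R$ and
\[
\alpha=\sum_{i=0}^6\binom{13}{2i}D^i\tilde D^{6-i}\equiv2^{12}D^6\not\equiv0\pmod\xi .
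\]
Taking the commutator with $B$ shows that $\xi^{13}$ divides $[B,E]$. So $E=0$ on $\partial M$ by Lemma \ref{commutant}(b). By induction on $r$, the fields $E$ and $U_j$ are flat on $\Omega\cap\partial M$.

\textit{Step 4. Conclusion.} The set of points of $\Omega$ at which $E,U_1,\dots,U_{14}$ are flat is nonempty and closed in $\Omega$. It is open by Step 2 and Lemma \ref{finite}. So $E=0$ on $\Omega$, and by density on $M$.

It follows that $A_\bc-A_{\tc}=a(x)\Pi$ on unit vectors, for a function $a$ on $M$. If $S_\bc=S_{\tc}$ for $\omega\in\Lambda$, then $Ia=0$. Proposition \ref{poly}(b) with $m=0$ gives $a=0$. \qed

\subsection{Proof of Theorem \ref{nonloc}}
We first determine what one ray can see. This is a form of the classical uniqueness theorem for Dirac systems, and the proof adapts the Liouville argument of \cite{Be}. Where $B\neq0$, write $B=\mu N$ with $\mu=\sqrt D$.

\begin{lemma}\label{ray}
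Assume \eqref{S0} on a geodesic along which $B$ and $\tilde B$ never vanish. Then $\int_\gamma\mu=\int_\gamma\tilde\mu$. In a parallel frame, $N(t)=\tilde N(\tilde t)$ whenever $\int_0^t\mu=\int_0^{\tilde t}\tilde\mu$.
\end{lemma}

\begin{proof}
Use the parameter $s=\int_0^t\mu\in[0,l]$, so that $Y'=-\mathrm i\omega NY$. Choose a smooth $R(s)\in SO(2)$ whose columns satisfy $NR_\pm=\pm R_\pm$. For $\Im\omega\geq0$, write the solution with initial value $R_+(0)$ as $e^{-\mathrm i\omega s}(m_+R_++m_-R_-)$. Then
\[
m_+'=qm_-,\qquad m_-(s)=-\int_0^se^{2\mathrm i\omega(s-r)}q(r)m_+(r)\,\dd r,
\]
with $q$ smooth and independent of $\omega$. By Gronwall's inequality and one integration by parts, this solution is $e^{-\mathrm i\omega s}(R_+(s)+O(1/\omega))$. Likewise, the solution with final value $R_-(l)$ is $e^{\mathrm i\omega(s-l)}(R_-(s)+O(1/\omega))$. For $\Im\omega\leq0$ the signs are exchanged. In particular, for real $\omega$,
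\[
S^0_\bc=\sum_\pm e^{\mp\mathrm i\omega l}R_\pm(l)R_\pm(0)^T+O(1/\omega).
\]
Do the same for $\tilde B$, with its own parameter. By \eqref{S0}, $l=\tilde l$, and after a possible change of sign $R=\tilde R$ at both ends. So $\tilde Y(s)Y(s)^{-1}$ maps the special solutions for $N$ to those for $\tilde N$. It therefore equals $\tilde R(s)R(s)^{-1}+O(1/\omega)$ in both half-planes. Being entire, it is constant, and it is the identity at $\omega=0$. Hence $R=\tilde R$.
\end{proof}

\textit{Step 1. The equations.} Let $\phi_t$ be the geodesic flow. By Lemma \ref{ray} there is a smooth real function $u$ on $SM$ near the lift of $\gamma_0$, zero at the initial points of geodesics, such that in parallel frames
\begin{equation}\label{shift}
\tilde N=N\circ\phi_u,\qquad\tilde\mu=(1+Xu)\,\mu\circ\phi_u .
\end{equation}
Write $\tilde B=(1+\kappa)B+E$, where $\kappa$ is a function of $x$ and $E$ is a section of a fixed complement of $\R B$ in $\mathfrak B$. Below, $O(u)$ and $O(E)$ denote expressions linear in $u$ and $E$ with smooth coefficients. Taking the commutator of the first equation in \eqref{shift} with $N$ gives
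\begin{equation}\label{angle}
u\,\big([B,XB]+O(u)\big)=(\mu/\tilde\mu)\,[B,E].
\end{equation}
Both sides lie in the line of skew endomorphisms of $v^\perp$, so we treat them as scalars.

Suppose that
\begin{equation}\label{base}
E(x_1)=0,\qquad u(x_1,v_1)=0,\qquad[B,XB](x_1,v_1)\neq0 .
\end{equation}
Then $1+\kappa(x_1)>0$ by \eqref{shift}. Near $(x_1,v_1)$, equation \eqref{angle} gives $u=\lambda(x,v)E(x)$ with a smooth linear functional $\lambda$. Wherever $E(x)=0$,
\[
\lambda=\frac{[B,\,\cdot\,]}{(1+\kappa)[B,XB]} .
\]
The second equation in \eqref{shift} gives $Xu=\kappa+O(E)$, that is,
\begin{equation}\label{sys}
\lambda(x,v)\nabla_vE-\kappa+O(E)=0\qquad\text{for all $v$ near }v_1 .
\end{equation}
Give $E$ weight $1$, and give $\kappa$ and the equations weight $0$. At a point where $E=0$, an element $(E_*,\kappa_*)$ of the kernel of the symbol satisfies
\begin{equation}\label{symb2}
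\xi\,[B,E_*]=(1+\kappa)\kappa_*[B,XB]
\end{equation}
for unit $v$ near $v_1$, hence identically by homogeneity. Since $\bc$ is twisted, $\kappa_*=0$. Then $E_*=0$ by Lemma \ref{commutant}(a). The symbols of the equations \eqref{sys} span a finite dimensional space, so finitely many directions $v$ give an injective symbol. By Lemma \ref{finite}, if \eqref{base} holds and $\tilde B-B$ is flat at $x_1$, then $\tilde B=B$ near $x_1$.

\textit{Step 2. The initial point.} For $x\in\partial M$ near $\gamma_0(0)$ we have $u(x,v)=0$ for $v$ near $\dot\gamma_0(0)$. So $E(x)=0$ by \eqref{angle} and Lemma \ref{commutant}(a), and \eqref{base} holds for a suitable $v_1$. Let $\rho$ define $\partial M$, and suppose $\kappa=\rho^r\kappa_*$ and $E=\rho^{r+1}E_*$ with $r\geq0$. By \eqref{sys}, equation \eqref{symb2} holds on $\partial M$ with $\xi=(r+1)\dd\rho$. Hence $\kappa_*$ and $E_*$ vanish there. By induction $\tilde B-B$ is flat at $\gamma_0(0)$, and so it vanishes near that point.

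\textit{Step 3. Continuation.} Suppose $\tilde B=B$ near $\gamma_0([0,t_1))$ with $t_1>0$, and put $x_1=\gamma_0(t_1)$. Then $u=0$ near the lift of $\gamma_0([0,t_1))$. So $\tilde B-B$ is flat at $x_1$, and $u(x_1,\cdot)$ is flat at $\dot\gamma_0(t_1)$. On the other hand $[B,XB](x_1,\cdot)$ is analytic and not identically zero. Hence there is $v_1$ near $\dot\gamma_0(t_1)$ at which both $[B,XB]$ and the parenthesis in \eqref{angle} are nonzero. As $E(x_1)=0$, we get $u(x_1,v_1)=0$. Thus \eqref{base} holds and $\tilde B=B$ near $x_1$. The equality therefore propagates along all of $\gamma_0$. \qed

\subsection{Genericity of the hypotheses}

\begin{lemma}\label{generic}
Every anisotropic tensor with cubic symmetry is nondegenerate. For $\bc$ in a residual subset of $C^\infty$, the points where $\bc$ is degenerate or not twisted lie in a finite union of submanifolds of codimension at least $2$, and the zero set of $B_\bc$ in $SM$ has codimension $2$.
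\end{lemma}

For such $\bc$ the nondegenerate set is open, dense and connected, and it meets $\partial M$. The exceptional unit vectors form a set of dimension at most $3$, while geodesics depend on $4$ parameters. So almost every geodesic avoids them, as claimed in the introduction.

\begin{proof}
An anisotropic cubic tensor is an isotropic one plus a nonzero multiple of $\sum e_i^{\otimes4}$. For the latter, a direct computation gives $\Delta=\Delta_+\Delta_-$ with
\[
\Delta_\pm=v_2^2v_3^2+v_1^2\big(e^{\pm2\pi\mathrm i/3}v_3^2+e^{\mp2\pi\mathrm i/3}v_2^2\big).
\]
These quartics are not proportional. They are irreducible, as one sees by regarding them as quadratics in $v_1$.

The map $\bc\mapsto B_\bc(v)$ has rank $2$ for each real unit $v$. By the transversality theorem, it remains to show that the algebraic set of degenerate or untwisted $1$-jets has codimension at least $2$. We may work over $\C$.

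\textit{Step 1. Nondegeneracy.} Identify $\C^3$ with binary quadratic forms, and trace-free symmetric matrices with binary quartics. If $v=zw$ is a product of independent linear forms, then $z^2,w^2$ is a null basis of $v^\perp$, and $\langle z^2,w^2\rangle$ is a constant multiple of $|v|^2$. Hence $\Delta(zw)$ is a nonzero constant times $b(z,w)b(w,z)$. Here $b(z,w)$, of bidegree $(6,2)$, is the quadratic form $\bc$ evaluated at the quartic $z^3w$. A factor of $\Delta$ has some bidegree $(r,r)$ in $(z,w)$. So $\Delta$ is irreducible whenever $b$ is.

In affine coordinates the coefficients of $z^3w$ include $a_0=1$, $a_1=3z+w$, $a_3=z^3+3z^2w$ and $a_4=z^3w$. The quadratic form $s(a_0^2+a_3a_4)+t(a_4^2+a_0a_1)$ gives
\[
b=z^5(3s+tz)\,w^2+(sz^6+t)\,w+(s+3tz).
\]
For $(s,t)\neq0$ the three coefficients have no common zero, including $z=\infty$. The discriminant
\[
s^2z^{12}-12t^2z^7-38stz^6-12s^2z^5+t^2
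\]
is not a square. This is clear if $st=0$. Otherwise a square root would have the form $c_0+c_5z^5+c_6z^6$ with $c_5c_6\neq0$, and would produce a term $z^{11}$. So $b$ is irreducible. The algebraic cone of tensors with reducible or zero $b$ thus meets a $2$-plane only at the origin, and has codimension at least $2$.

\textit{Step 2. Twisting.} Fix a nondegenerate value of $\bc$ and a linear form $\xi\ne0$. We have $XB=\sum v^iE_i$ with arbitrary $E_i\in\mathfrak B_x$. Let $\mathcal W$ be the space of restrictions of the functions $[B,E]$ to $\{\xi=0\}$. Take three generic points $v_{(1)},v_{(2)},v_{(3)}$ of this plane, and vectors $m\perp v_{(1)}$, $m'\perp v_{(2)}$. The quadratic form $\epsilon\mapsto\epsilon(m,m)\epsilon(m',m')$ on symmetric matrices defines an $E$. Its value $E(v)$ is $(m\cdot v)(m'\cdot v)$ times the trace-free part of the symmetric product of $\Pi m$ and $\Pi m'$. It vanishes at $v_{(1)}$ and $v_{(2)}$, and for generic $m,m'$ it does not commute with $B$ at $v_{(3)}$. Permuting the points gives $\dim\mathcal W\geq3$.

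No nonzero finite dimensional space of rational functions is invariant under multiplication by a nonconstant one. So the products of $\mathcal W$ with linear forms span a space of dimension at least $4$. Thus the vanishing of $[B,XB]$ on $\{\xi=0\}$ imposes at least four independent conditions on $(E_1,E_2,E_3)$. The planes depend on two parameters, so the untwisted jets have codimension at least $2$.
\end{proof}

\end{document}
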